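\documentclass[12pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\oGr}{\overline{\operatorname{Gr}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbf A}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}

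\begin{document}

\title[Local finiteness of $p$-adic Hecke operators]{Local finiteness of $p$-adic Hecke operators with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve over a $p$-adic field and $G$ a split semisimple group. Consider the Hecke operators on Schwartz half-densities on the stack of $G$-bundles on $X$ with an arbitrary level structure, with coefficients in an admissible representation $\pi$ of the group of changes of this structure. Under a growth condition on $\pi$, we show that they act locally finitely, with finite multiplicities, and that their eigenvalues are algebraic over the field of definition of $\pi$. We also show that Schwartz half-densities are square integrable. In particular, for every $G$ and every hyperbolic curve, with or without parabolic points, the Hecke spectrum on $L^2$ is pure point and consists of algebraic numbers.
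\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $F$; nothing is assumed about its reduction. Let $G$ be a split connected semisimple group with split maximal torus $T$, and $\Sigma\subset X$ an effective divisor, possibly empty or non-reduced. Denote by $\Bun$ the stack of $G$-bundles on $X$ and by $\Bun_\Sigma$ the stack of $G$-bundles trivialized on $\Sigma$. The group $\Gamma$ of maps $\Sigma\to G$ acts on $\Bun_\Sigma$.

Let $\cS$ be the space of Schwartz half-densities on $\Bun_\Sigma(F)$. For a dominant coweight $\lambda$ and a closed point $x\in X\setminus\Sigma$, Braverman and Kazhdan (\cite{BK1,BK2,BK3}) defined the {\bf Hecke operator} $H_\lambda(x)$ on $\cS$, which integrates over the modifications of type $\lambda$ at $x$. We normalize it by choosing a nonzero cotangent vector at $x$ and giving rings of integers volume $1$. These operators generate a commutative algebra $\bA$ which commutes with $\Gamma(F)$. So for every smooth representation $\pi$ of $\Gamma(F)$ the algebra $\bA$ acts on the space of coinvariants
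$$
\cS(\pi):=(\cS\otimes\pi)_{\Gamma(F)}.
$$
Our aim is to determine the nature of its spectrum.

For a cocharacter $\nu$ of $T$ put $|\nu|:=\sum_{\alpha>0}|\langle\alpha,\nu\rangle|$. We will assume that for every $\nu\ne0$ and every matrix coefficient $m$ of $\pi$,
\begin{equation}\label{growth}
\lim_{j\to+\infty}q^{(1-g)|\nu|j}\,m(\nu(\varpi)^j)=0.
\end{equation}
This holds if $g\ge2$ and $\pi$ is unitary. By \eqref{HC} below, it also holds if $\Sigma$ is reduced, $2g-2+\deg\Sigma>0$ and $\pi$ is tempered.

\begin{theorem}\label{th1}
Let $\pi$ be an admissible representation satisfying \eqref{growth}.

(i) The algebra $\bA$ acts locally finitely on $\cS(\pi)$, and the generalized eigenspace $\cS(\pi)_\beta$ of every character $\beta$ of $\bA$ is finite dimensional.

(ii) Suppose that $\pi$ is defined over a subfield $k\subset\mathbb C$ containing $\sqrt p$. If $\cS(\pi)_\beta\neq0$ then the numbers $\beta(H_\lambda(x))$, for all $\lambda$ and $x$ together, generate a finite extension of $k$.
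\end{theorem}

To pass to Hilbert spaces, consider the following two situations.

(a) $g\ge2$, $\Sigma$ is arbitrary, and $\pi$ is admissible and unitary.

(b) $\Sigma$ is reduced, $2g-2+\deg\Sigma>0$, and $\pi$ is a unitary principal series representation.

In case (a) let $\cH(\pi)$ be the space of square integrable half-densities on $\Bun(F)$ with values in the Hilbert bundle attached to $\pi$. In case (b) let $\cH(\pi)$ be the space of square integrable half-densities, twisted by the inducing character, on the stack of bundles with a Borel reduction along $\Sigma$. In both cases the integral is taken over the dense open locus of objects with finite automorphism groups. For $\Sigma=\emptyset$, or for the trivial inducing character, this is the Hilbert space of the analytic Langlands correspondence (\cite{EFK1}).

\begin{theorem}\label{th2}
Assume (a) or (b).

(i) Schwartz half-densities are square integrable. That is, integration along the fibers of charts converges almost everywhere and defines a map $\iota:\cS(\pi)\to\cH(\pi)$ with dense image.

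(ii) The space $\cH(\pi)$ is the Hilbert direct sum of finite dimensional joint eigenspaces of the Hecke operators. These eigenspaces lie in the image of $\iota$, and the eigenvalues satisfy Theorem \ref{th1}(ii).
\end{theorem}

Etingof and Kazhdan (\cite{EK}) showed that the eigenvalues of the integral operator on $L^2(\mathbb Z_p)$ with a homogeneous kernel $|P(x,y)|^s$ are reciprocal zeros of $q$-hypergeometric Wronskians, hence presumably transcendental. They contrast this with Kontsevich's prediction (\cite{K}) that Hecke operators form a ``$p$-adic integrable system'' and therefore have algebraic eigenvalues. The prediction was confirmed in \cite{EFK2} for $G=PGL_2$ and $\mathbb P^1$ with four parabolic points, and the introduction of \cite{EFK2} states the expectation that it holds for a general group and a general curve. Theorems \ref{th1} and \ref{th2} prove this expectation, and extend it to wild ramification.

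Theorem \ref{th2}(i) for $\Sigma=\emptyset$ is the square integrability assertion in the conjecture of \cite{BK2}, Section 3. Kazhdan and Polishchuk (\cite{KP}) proved its parabolic version for $G=PGL_2$ and $X=\mathbb P^1$. We note that boundedness and compactness of Hecke operators on $\cH(\pi)$ are neither used nor proved here, and that we do not prove that $\iota$ is injective.

The proof of Theorem \ref{th1} is a descent on frequency. A rapidly oscillating half-density is a sum of wave packets, and a wave packet is attached to a cotangent vector, i.e., to a Higgs field $\theta$. If $\theta$ is not nilpotent, the packet is an eigenvector, with nonzero eigenvalue, of an oscillating combination of Hecke operators. If $\theta$ is nilpotent, the packet can be rewritten in another chart with a lower frequency. What is left is finite dimensional.

\begin{remark}
Several ideas come from earlier work. The descent is modeled on Howe's proof of his finiteness theorem for $\mathfrak{gl}_n$ (\cite{Ho}), and wave packets are used as in Heifetz's theory of wave front sets (\cite{He}). Proposition \ref{ell} is a $p$-adic counterpart of the theorem of \cite{AGKRRV} that Hecke eigensheaves have nilpotent singular support; Lemmas \ref{point} and \ref{momentum} are adapted from the geometry used there and in \cite{NY}. The contraction of very unstable strata is due to Drinfeld and Gaitsgory (\cite{DG}), and it was applied to Schwartz spaces in \cite{BK2,BKP}. We need a version with coefficients and with control of frequency.
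\end{remark}

The paper is arranged in the following way. In Section 2 we recall Schwartz spaces and Hecke operators and introduce wave packets. In Section 3 we compute the action of Hecke operators on non-nilpotent packets. In Section 4 we treat nilpotent packets and unstable bundles and prove Theorem \ref{th1}. In Section 5 we prove Theorem \ref{th2}. Section 6 contains examples.

\section{Schwartz spaces and Hecke operators}

\subsection{Charts and boxes}

We use the following description of $\cS$ (see \cite{BK2}, Section 2). Let $\omega$ be the canonical bundle of $\Bun$; its pullback is the canonical bundle of $\Bun_\Sigma$. A {\bf chart} is a smooth morphism $\cE:Y\to\Bun_\Sigma$ from an $F$-variety. A {\bf test section} on it is a locally constant compactly supported section $f$ of $|\omega_Y|\otimes|\cE^*\omega|^{-\frac12}$ on $Y(F)$. The space $\cS$ is spanned by the classes $\cE_*f$, which are linear in $f$, and the relations say that the class is unchanged by integration along the fibers of a smooth morphism of charts. In particular, if $\sigma$ is an analytic isomorphism between open subsets of two charts and $\cE'\circ\sigma\cong\cE$, then $\cE_*\sigma^*f=\cE'_*f$ (lift $f$ to the fiber product of the charts, concentrating it near the graph of $\sigma$).

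Every $F$-point lies on a chart, and the images of open subsets of charts define a topology on the set of isomorphism classes $\Bun_\Sigma(F)$. We identify $\g={\rm Lie}\,G$ with its dual by the Killing form $(\ ,\ )$. Then cotangent vectors to $\Bun_\Sigma$ at $E$ are {\bf Higgs fields} $\theta\in H^0(X,\ad E\otimes\omega_X(\Sigma))$.

A {\bf box} is an open subset $V\subset Y(F)$ with analytic coordinates $V\cong\cO^d$ and a locally constant trivialization, by which we regard test sections as functions. A function has {\bf level} $n$ if it is invariant under translations by $\varpi^n\cO^d$. Let $\cS_n(V)\subset\cS$ be the space of classes of such functions, and $\cS_n(V,\pi)$ the image of $\cS_n(V)\otimes\pi$ in $\cS(\pi)$. We use the same notation when $V$ is a finite disjoint union of boxes.

\begin{lemma}\label{perturb}
Let $B_0$ be a closed subvariety of a possibly singular variety $B$. Let $\cE_b:Y\to\Bun_\Sigma$, $b\in B$, be an algebraic family of morphisms, defined on an \'etale neighborhood of $(y_0,b_0)\in Y(F)\times B_0(F)$, whose restriction to $B_0$ is a fixed chart $\cE$. Then near $(y_0,b_0)$ there is an analytic family of maps $\sigma_b$, with $\sigma_b={\rm id}$ for $b\in B_0$, such that $\cE_b\circ\sigma_b\cong\cE$. For $b$ near $b_0$ and all $f$ supported near $y_0$,
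\begin{equation}\label{move}
(\cE_b)_*f=\cE_*(f\circ\sigma_b).
\end{equation}
\end{lemma}

\begin{proof}
The smooth morphism $(Y\times B)\times_{\Bun_\Sigma}Y\to Y\times B$ has a diagonal section over $Y\times B_0$. By Hensel's lemma it extends to a neighborhood of $(y_0,b_0)$. This gives the maps $\sigma_b^{-1}$. Near $(y_0,b_0)$ they preserve the measure and any trivialization which is locally constant in $(y,b)$, whence \eqref{move}.
\end{proof}

Differentiating in $b$ at a point of $B_0$, we get
\begin{equation}\label{KS}
\langle\cE^*\theta,\partial_b\sigma_b\rangle=-\langle\theta,\partial_b\cE_b\rangle,
\end{equation}
where $\partial_b\cE_b$ is the Kodaira--Spencer class. Also, by \eqref{move} the class $(\cE_b)_*f$ is locally constant in $b$. In particular, $\cS$ is a smooth representation of $\Gamma(F)$. So the finite dimensional space $\cS_n(V)$ is fixed by a compact open subgroup $K$, and $\cS_n(V,\pi)$ is a quotient of $\cS_n(V)\otimes\pi^K$. Thus $\dim\cS_n(V,\pi)<\infty$ for admissible $\pi$.

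\subsection{Wave packets}

Fix a character $e$ of $F$ which is trivial on $\cO$ but not on $\varpi^{-1}\cO$. A {\bf wave packet} of order $n$ on a box is a function
$$
f(y)=1_D(y)\,e(\varpi^{-n}\xi\cdot y),
$$
where $D$ is a ball and $\xi\in F^d$, $|\xi|=1$. We say that a statement holds for {\bf packets near} $(y_0,\xi_0)$ if this point has a neighborhood $\mathcal N$ such that the statement is true whenever $D\times\{\xi\}\subset\mathcal N$ and $n\ge n_0(D)$.

\begin{lemma}\label{compare}
Let $V,V'$ be boxes in charts $\cE,\cE'$, and let $y_0\in V$, $y_0'\in V'$ have the same image in $\Bun_\Sigma(F)$.

(i) There is $c$ such that for $n\gg0$ the classes of all functions of level $n$ supported in a fixed small neighborhood of $y_0$ lie in $\cS_{n+c}(V')$.

(ii) If $\xi_0=\cE^*\theta$ and $|\cE'^*\theta|\le q^{-c}$, then the classes of packets of order $n$ near $(y_0,\xi_0)$ lie in $\cS_{n-c}(V')$.
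\end{lemma}

\begin{proof}
Choose coordinates $(y',z)$ on a small ball in the fiber product of the charts, so that the projection to $V$ is a submersion $y=y(y',z)$. Lifting $f$ to this ball and pushing it to $V'$, we obtain the function
$$
f'(y')=\int f(y(y',z))\chi(y',z)|dz|
$$
with the same class, where $\chi\ge0$ is a fixed locally constant function. Since $y(y',z)$ is Lipschitz, (i) follows. In (ii), the $y'$-derivative of $\xi_0\cdot y$ at the center of the ball is $\cE'^*\theta$. So if the ball is small and $\xi$ is near $\xi_0$, then $\xi\cdot y$ is Lipschitz in $y'$ with constant $q^{-c}$, and $f'$ has level $n-c$.
\end{proof}

\begin{lemma}\label{vanish}
If $\xi_0$ is not of the form $\cE^*\theta$, then packets near $(y_0,\xi_0)$ have class zero. In the setting of Lemma \ref{perturb} this holds for all the charts $\cE_b$ with $b$ near $b_0$, uniformly in $b$.
\end{lemma}

\begin{proof}
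Choose $v$ in the kernel of $d\cE$ at $y_0$ with $\xi_0\cdot v\neq0$. Moving the diagonal section of $Y\times_{\Bun_\Sigma}Y\to Y$, we get analytic maps $\sigma'_z$, for $z\in F$ near $0$, such that $\sigma'_0={\rm id}$, $\cE\circ\sigma_z'\cong\cE$ and $\partial_z\sigma'_z(y_0)|_{z=0}=v$. So $(\cE_b)_*f$ is the class of the average of $f\circ\sigma_b\circ\sigma'_z$ over a ball $Z\ni0$. Take $Z$ so small that the $\sigma'_z$ preserve $1_D\circ\sigma_b$. The map $z\mapsto\xi\cdot\sigma_b\sigma'_z(y)$ has a derivative of constant nonzero absolute value, so it carries the Haar measure of $Z$ to that of a ball of fixed radius. Hence the average is zero for large $n$.
\end{proof}

\subsection{Hecke operators}\label{hecke}

Let $x_0\in X\setminus\Sigma$ be a closed point with residue field $F'$. We view it as a point of $X(F')$; all nearby points of $X(F')$ have the same residue field. Let $t$ be an \'etale coordinate on $X_{F'}$ vanishing at $x_0$. We identify a point $x$ near $x_0$ with $t(x)\in F'$, and normalize $H_\lambda(x)$ by $dt$. Varieties over $F'$ are regarded as $F$-varieties by restriction of scalars.

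Let $\cE$ be a chart and $y_0\in Y(F)$. Suppose that the fiber of $\cE(y_0)$ at $x_0$ is a trivial torsor; otherwise $G$ should be replaced in this subsection by the automorphism group of this fiber. Trivialize the universal bundle on an \'etale neighborhood of $(y_0,x_0)$. For $h\in\Gr(F')=G(F'((t)))/G(F'[[t]])$, let $\cE^{x,h}$ be the family obtained from $\cE$ by regluing at $x$ by means of $h(t-x)$. Put $\cE^h:=\cE^{0,h}$.

Call the chart {\bf deep} if the trivialization defines a smooth morphism $Y\to\Bun_{\Sigma+Nx_0}$, where $N$ is large compared to the coweights in use. Any chart becomes deep when multiplied by a suitable variety of changes of trivialization. This replaces $f$ by its product with the normalized indicator function of a small ball, and $\xi$ by $(\xi,0)$. So we may assume that the chart is deep. Then for $h$ in the Schubert variety $\oGr_\lambda$ the map $\cE^h$ is a composition of smooth maps $Y\to\Bun_{\Sigma+Nx_0}\to\Bun_\Sigma$. Hence $\cE^{x,h}$ is a chart for $x$ near $0$.

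For $f$ supported near $y_0$ the Hecke operator is given by
\begin{equation}\label{H}
H_\lambda(x)\,\cE_*f=\int_{\Gr_\lambda(F')}\cE^{x,h}_*f\;|dh|.
\end{equation}
Here the isomorphism of Beilinson and Drinfeld makes the integrand a density. We need only the following facts (\cite{BK1}; \cite{BK2}, Section 5; \cite{EFK1}, Section 1.2). The projective variety $\oGr_\lambda$ is Gorenstein with rational singularities. When test sections are identified with functions as above, $|dh|$ is, locally on $\oGr_\lambda(F')$, a positive constant times the absolute value of a generator of the canonical sheaf. In particular, it is a finite measure.

Let us say that an ideal $I\subset\bA$ is {\bf open} if for every $\lambda$ and $x_0$ it contains $H_\lambda(x)-H_\lambda(x_0)$ for all $x$ near $x_0$.

\begin{lemma}\label{open}
(i) The annihilator of any vector of $\cS$ or $\cS(\pi)$ is open.

(ii) The space $\cS$ has a $\mathbb Q(\sqrt p)$-structure preserved by $\Gamma(F)$ and by all $H_\lambda(x)$.
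\end{lemma}

\begin{proof}
By Lemma \ref{perturb}, the integrand of \eqref{H} is locally constant in $(x,h)$. Since $\oGr_\lambda(F')$ is compact, (i) follows. For (ii), use trivializations given by absolute values of algebraic sections, and functions with values in $\mathbb Q(\sqrt p)$. The relations defining $\cS$ are defined over this field. The integral \eqref{H} is a finite sum whose coefficients are volumes of compact open subsets of $\oGr_\lambda(F')$. On a resolution of singularities these volumes become finite sums of products of geometric series, so they lie in $\mathbb Q(\sqrt p)$.
\end{proof}

\section{Action of Hecke operators on wave packets}

For an ideal $I\subset\bA$ and an $\bA$-module $\mathcal M$, put
$$
\mathcal M^I:=\{v\in\mathcal M:\ Pv=v\text{ for some }P\in I\}.
$$
This is a submodule, since $1+I$ is closed under multiplication. In this section we prove

\begin{proposition}\label{ell}
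Let $I$ be an open ideal, and let $\xi_0=\cE^*\theta$, where $\theta$ is a Higgs field on $E=\cE(y_0)$ which is not nilpotent at the generic point of $X$. Then the classes of packets near $(y_0,\xi_0)$ lie in $\cS^I$.
\end{proposition}

\subsection{The choice of a point and a coweight}

Let $W$ be the Weyl group and $\mathfrak t={\rm Lie}\,T$.

\begin{lemma}\label{point}
There exist a closed point $x_0\notin\Sigma$ with residue field $F'$, a trivialization of $E$ on an \'etale neighborhood of $x_0$ with the same residue field, and a cocharacter $\mu\ne0$ with centralizer $\mathfrak m\subset\g$, with the following properties.

(i) $\theta=(\theta_s+\theta_n)dt$, where $\theta_s\in\mathfrak t[[t]]$, and $\theta_n$ takes values in the nilradical of a Borel subalgebra $\mathfrak b_{\mathfrak m}\supset\mathfrak t$ of $\mathfrak m$.

(ii) $\alpha(\theta_s(0))\ne0$ for every root $\alpha$ with $\langle\alpha,\mu\rangle\neq0$.

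(iii) $(\theta_s(0),\eta)\neq(\theta_s(0),\mu)$ for every cocharacter $\eta\ne\mu$ in the convex hull of $W\mu$, in particular for $\eta=0$.
\end{lemma}

\begin{proof}
Let $t$ be a nonconstant function on $X$. Over a finite extension of $F(X)$ we can trivialize $E$ so that the semisimple part $\theta_s\neq0$ of $\theta/dt$ lies in $\mathfrak t$. Let $\Lambda$ be the space of rational coweights $\eta$ with $(\theta_s,\eta)=0$. The Killing form is positive definite on rational coweights, and $\Lambda^\perp\neq0$. Choose a cocharacter $\mu\in\Lambda^\perp$ which is killed only by the roots that vanish on $\Lambda^\perp$.

A root kills $\theta_s$ iff its coroot lies in $\Lambda$, i.e., iff it kills $\mu$. So the nilpotent part $\theta_n$ lies in $\mathfrak m$, and we can conjugate it into $\mathfrak b_{\mathfrak m}$ without changing $\theta_s$. For $\eta$ as in (iii) we have $(\mu-\eta,\mu)>0$, so $\mu-\eta\notin\Lambda$ and $(\theta_s,\mu-\eta)\ne0$.

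Thus the required conditions hold everywhere on some curve $\widetilde X$ \'etale over $X\setminus\Sigma$. Choose $F'$ with $\widetilde X(F')\neq\emptyset$. The image of $\widetilde X(F')$ in $X(F')$ is open, so it contains a point $x_0$ defined over no smaller field. Finally, replace $t$ by $t-t(x_0)$.
\end{proof}

Let $\lambda$ be the dominant element of $W\mu$.

\begin{lemma}\label{momentum}
Let $h\in\oGr_\lambda(F')$ be such that $\Ad(h^{-1})\theta$ is regular at $t=0$. Then
$$
\Res(\theta,\partial_th\cdot h^{-1})=(\theta_s(0),\eta)
$$
for a cocharacter $\eta$ in the convex hull of $W\mu$, and $\eta=\mu$ iff $h=t^\mu$.
\end{lemma}

\begin{proof}
By the regularity assumption, the residue does not depend on the representative of $h$. Let $\mathfrak b$ be the Borel subalgebra containing $\mathfrak b_{\mathfrak m}$ for which $\mu$ is antidominant, and $U$ the corresponding unipotent group. By the Iwasawa decomposition we may take $h=ut^\eta$ with $u\in U(F'((t)))$. Since $\theta$ takes values in $\mathfrak b$, the residue equals $(\theta_s(0),\eta)$. The $U(F'((t)))$-orbit of $t^\eta$ meets $\oGr_\lambda$ only if $\eta$ is in the convex hull of $W\mu$, and for $\eta=\mu$ the intersection is the point $t^\mu$ (\cite{MV}, Section 3).
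\end{proof}

\subsection{Separation of one modification}\label{sep}

By \eqref{KS}, if $\Ad(h^{-1})\theta$ is regular then moving the point $x$ changes the phase of a packet at the rate $\epsilon\Res(\theta,\partial_th\cdot h^{-1})$, where $\epsilon$ is a universal sign. Put $\tau_0:=\epsilon(\theta_s(0),\mu)$. Let $\cO'$ be the ring of integers of $F'$ and $\Tr=\Tr_{F'/F}$. The function
$$
\chi(\tau):=\int_{\cO'}e\big(\varpi^{-c}\Tr((\tau-\tau_0)w)\big)|dw|
$$
is the indicator of a ball around $\tau_0$. Fix $c$ so large that $\chi$ vanishes at the finitely many points $\epsilon(\theta_s(0),\eta)$ with $\eta$ as in Lemma \ref{point}(iii). Define
$$
P_n:=\int_{\cO'}e\big(-\varpi^{-c}\Tr(\tau_0w)\big)H_\lambda(\varpi^{n-c}w)|dw|.
$$
By Lemma \ref{open}(i), on any given vector $P_n$ agrees with a finite Riemann sum. The total weight of this sum is $\chi(0)=0$, so it belongs to $I$ once $n$ is large.

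We claim that if $\Omega$ is a sufficiently small compact open neighborhood of $t^\mu$ in $\Gr_\lambda(F')$, then for packets $f$ near $(y_0,\xi_0)$,
\begin{equation}\label{Pn}
P_n\,\cE_*f=\int_\Omega\cE^h_*f\,|dh|.
\end{equation}
By compactness, it suffices to find the contribution to \eqref{H} of a neighborhood of each $h_0\in\oGr_\lambda(F')$.

Since the chart is deep, the pullback to $Y$ is injective on Higgs fields with a pole of order $\le N$ at $x_0$. So if $\Ad(h_0^{-1})\theta$ is not regular, then $\xi_0$ is not in the image of $(\cE^{h_0})^*$, and the contribution is zero by Lemma \ref{vanish}.

Otherwise $\xi_0=(\cE^{h_0})^*\theta$. Apply Lemma \ref{perturb} at $b_0=(0,h_0)$ and put $\widetilde\sigma_{x,h}:=\sigma_{x,h}\sigma_{0,h}^{-1}$. Then $\cE^{x,h}_*f=\cE^h_*(f\circ\widetilde\sigma_{x,h})$, and
$$
\xi\cdot\widetilde\sigma_{x,h}(y)=\xi\cdot y+\Tr(\tau(y,\xi,h)x)+O(|x|^2)
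$$
for a continuous function $\tau$. For $x=\varpi^{n-c}w$ and large $n$, the map $\widetilde\sigma_{x,h}$ preserves $D$ and the error term does not affect $f$. So
$$
f\circ\widetilde\sigma_{x,h}=e(\varpi^{-c}\Tr(\tau w))f,
$$
and integration over $w$ multiplies $f$ by $\chi(\tau(y,\xi,h))$. This factor is constant near $(y_0,\xi_0,h_0)$. By \eqref{KS} and Lemma \ref{momentum}, it equals $1$ if $h_0=t^\mu$ and $0$ otherwise. This proves \eqref{Pn}.

\subsection{The inverse modification and proof of Proposition \ref{ell}}

Consider the $F'$-vector spaces
$$
L_+:=\bigoplus_{\alpha}\ \bigoplus_{0\le j<\langle\alpha,\mu\rangle}t^j\g_\alpha,\qquad
L_-:=\bigoplus_{\alpha}\ \bigoplus_{0\le j<\langle\alpha,\mu\rangle}t^{-j-1}\g_{-\alpha},
$$
of the same dimension $r$ over $F$. The formulas $h=\exp(u)t^\mu$, $u\in L_+$, and $h'=t^{-\mu}\exp(v)$, $v\in L_-$, give coordinates on the orbits of $t^\mu$ and $t^{-\mu}$ near these points.

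The loop $h$ defines a trivialization of $\cE^h$ near $x_0$, with which $\cE^h$ is again deep. Since $\Ad(t^{-\mu})\theta=\theta$, the conditions of Lemma \ref{point} hold for the bundle $\cE^{t^\mu}(y_0)$ and the cocharacter $-\mu$. Let $P_n'$ be the corresponding operator. The argument of Subsection \ref{sep} is unaffected by the extra parameter $u$ near $0$. So, choosing first a small neighborhood $\Omega'$ of $v=0$, then a small neighborhood $\Omega$ of $u=0$, we get for packets near $(y_0,\xi_0)$
$$
P_n'P_n\,\cE_*f=C\int_{\Omega\times\Omega'}\cE^{\exp(u)\exp(v)}_*f\;|du\,dv|,\qquad C>0.
$$
For $v=0$ the modification is trivial, as $\exp(u)\in G(F'[[t]])$. Applying Lemma \ref{perturb} with $B_0=\{v=0\}$, we see that the right hand side is the class in the chart $\cE$ of the function
\begin{equation}\label{osc}
C\int_{\Omega\times\Omega'}1_D(\sigma_{u,v}(y))\,e\big(\varpi^{-n}\xi\cdot\sigma_{u,v}(y)\big)|du\,dv|,
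\end{equation}
where $\sigma_{u,0}={\rm id}$. Write
$$
\xi\cdot\sigma_{u,v}(y)=\xi\cdot y+w(y,\xi,u,v)\cdot v
$$
with $w$ analytic. By \eqref{KS},
$$
w(y_0,\xi_0,u,0)\cdot v=\pm\Tr\Res(\theta,\Ad(\exp u)v).
$$
This vanishes at $u=0$, and its term linear in $u$ is $\pm\Tr\Res([\theta,u],v)$.

This pairing is nondegenerate. Indeed, let $\fu$ be the sum of the $\g_\alpha$ with $\langle\alpha,\mu\rangle>0$. Then $L_+\cong\fu[[t]]/\Ad(t^\mu)\fu[[t]]$ is dual to $L_-$ under the residue pairing. The operator $\ad(\theta_s+\theta_n)$ preserves both lattices, and it is invertible on $\fu[[t]]$ by Lemma \ref{point}(ii). So it is invertible on $L_+$.

Therefore, for $(y,\xi)$ near $(y_0,\xi_0)$, the map $(u,v)\mapsto(w,v)$ is a change of coordinates near the origin whose Jacobian has constant absolute value. For a locally constant compactly supported amplitude $a$ and large $n$, Fourier inversion gives
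$$
\int a(w,v)e(\varpi^{-n}w\cdot v)|dw\,dv|=q^{-nr}a(0,0),
$$
uniformly in compact families of amplitudes. In \eqref{osc} the amplitude at $v=0$ is $1_D(y)1_\Omega(u)$. For $y\in D$ the point $w=v=0$ has $u\in\Omega$, provided that $D\times\{\xi\}$ is close enough to $(y_0,\xi_0)$. Thus we obtain
$$
P_n'P_n\,\cE_*f=C'q^{-nr}\,\cE_*f,\qquad C'>0.
$$
Replacing $P_n$ and $P'_n$ by Riemann sums, we get Proposition \ref{ell}. \qed

\section{Contractions and proof of Theorem \ref{th1}}

\subsection{Degeneration to a Levi subgroup}\label{degen}

Suppose that $E\in\Bun_\Sigma(F)$ has a reduction to a parabolic subgroup $P=MU$. Since $G\to G/P$ has Zariski local sections, after translating $E$ by $\Gamma(F)$ we may assume that the trivialization on $\Sigma$ is a trivialization of the $P$-bundle. Let $\nu$ be a cocharacter of the center of $M$ with positive weights on $\fu={\rm Lie}\,U$. Conjugation by $\nu(a)$ extends to a family of endomorphisms of $P$ parametrized by $a\in\mathbb A^1$. Applying them to the $P$-bundle, we get a family $E(a)$ such that
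\begin{equation}\label{family}
E(a)\cong\nu(a)E\quad\text{for }a\neq0,
\end{equation}
and $E(0)$ is induced from an $M$-bundle. A Higgs field $\theta$ on $E$ with values in $\fu$ gives, via \eqref{family}, a regular family of Higgs fields $\theta(a)$ on $E(a)$ with $\theta(0)=0$.

We will use the Harder--Narasimhan stratification (see \cite{DG}, Section 7). The {\bf type} of a bundle is a dominant rational coweight. It is upper semicontinuous, and only finitely many types lie below a given one.

\begin{lemma}\label{cover}
Let $\mathcal U\subset\Bun$ be a quasi-compact open substack. There is a finite union of boxes whose image meets every $\Gamma(F)$-orbit in $\Bun_\Sigma(F)$ lying over $\mathcal U$.
\end{lemma}

\begin{proof}
The map $\Bun_\Sigma(F)\to\Bun(F)$ is open. Its image is closed, because the class of a torsor under a smooth group is locally constant in families. So it suffices to show that the set of $F$-points of each Harder--Narasimhan stratum is quasi-compact. An open subset of $\Bun(F)$ containing $E(0)$ contains $E$. Thus we are reduced to the stack of semistable $M$-bundles of a given degree.

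This stack has the form $Z/GL_N$, where $Z$ has a projective good quotient (\cite{R,GS}; see also \cite{AHH}, Section 8). Its $F$-points come from $Z(F)$. Cover the $F$-points of the quotient by finitely many compact subsets of affine open sets, and embed the preimage of each affine set as a closed subvariety in a representation $\mathbb V$ of $GL_N$. It remains to show that a subset of $\mathbb V(F)$ on which all invariant polynomials are bounded can be moved pointwise by $GL_N(F)$ into a bounded set.

The set of unit vectors which are shortened by some element of $GL_N(F)$ is open. It contains all unit vectors of the null cone, since by Kempf's theorem (\cite{Ke}) these are contracted to $0$ by one-parameter subgroups defined over $F$. On the compact complement of this set the homogeneous invariants of positive degree have no common zero. So every sufficiently long vector of our subset can be shortened. As the absolute value is discrete, the claim follows.
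\end{proof}

\subsection{Nilpotent packets}

\begin{proposition}\label{nilp}
For every finite union of boxes $V$ there is a finite union of boxes $V'$ with the following property. Let $y_0\in V$, let $\xi_0=\cE^*\theta$ with $\theta$ nilpotent, and let $c$ be any integer. Then there is $\gamma\in\Gamma(F)$ such that the classes of packets of order $n$ near $(y_0,\xi_0)$ lie in $\gamma\cS_{n-c}(V')$.
\end{proposition}

\begin{proof}
The Jacobson--Morozov parabolic of $\theta$ at the generic point of $X$ is canonical. So it defines a reduction of $E=\cE(y_0)$ to some $P=MU$, over the field of definition of $(y_0,\theta)$, for which $\theta$ takes values in $\fu$. The pairs $(y,\theta)$ with $\theta$ nilpotent form a scheme of finite type. The reduction at the generic point of any irreducible subvariety of this scheme spreads out to a dense open subset. So by Noetherian induction we can choose such reductions so that all the bundles $E(0)$ lie over one quasi-compact $\mathcal U\subset\Bun$. Let $V'$ be given by Lemma \ref{cover} for this $\mathcal U$.

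After a translation by $\Gamma(F)$, the family $E(a)$ lifts near $a=0$ to an analytic path in $V'$. The pullback of $\theta(a)$ to $V'$ tends to zero with $a$. Choose $a\ne0$ for which its norm is at most $q^{-c}$, and apply \eqref{family} and Lemma \ref{compare}(ii).
\end{proof}

\subsection{Very unstable bundles}

\begin{proposition}\label{bounded}
Let $\pi$ be as in Theorem \ref{th1}. There is a finite union of boxes $V_0$ such that for every finite union of boxes $V$ there is $c$ with
\begin{equation}\label{dom}
\cS_n(V,\pi)\subset\cS_{n+c}(V_0,\pi),\qquad n\gg0.
\end{equation}
\end{proposition}

\begin{proof}
Put $C:=\max(0,2g-2+\deg\Sigma)$. There are finitely many types $\mu$ with $\langle\alpha_i,\mu\rangle\le C$ for all simple roots $\alpha_i$. By Lemma \ref{cover}, we can choose $V_0$ meeting all orbits of these types.

Call a point of $\Bun_\Sigma(F)$ {\bf good} if it lies on a box satisfying \eqref{dom}. Good points form an open $\Gamma(F)$-stable set. By Lemma \ref{compare}(i), \eqref{dom} holds for every $V$ consisting of good points. We show by induction on the type $\mu$ that every point $E$ is good. We may assume that $\langle\alpha_i,\mu\rangle>C$ for some $i$.

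{\it Step 1: a contracting chart.} Let $P=MU$ be the standard maximal parabolic attached to $\alpha_i$, and $P^-=MU^-$ the opposite one. The canonical reduction of $E$ gives a $P$-reduction, and $E(0)$ also has type $\mu$. If $E(0)$ is good then so is $E$. So we may assume that $E$ is induced from an $M$-bundle trivialized on $\Sigma$.

Take a small affine chart $Y_M$ of the stack of such $M$-bundles through this point. The types $\mu'$ occurring on it differ from $\mu$ by nonpositive combinations of simple coroots of $M$. So $\langle\alpha_i,\mu'\rangle\ge\langle\alpha_i,\mu\rangle$, and $\mu'$ is also the type of the induced $G$-bundle. All slopes of the vector bundle associated with $\fu$ exceed $C$. Hence on $Y_M$
\begin{equation}\label{van}
H^1(X,\fu(-\Sigma))=0,\qquad H^0(X,\fu^-)=0.
\end{equation}

Let now $\nu$ be a cocharacter of the center of $M$ with positive weights on $\fu^-$. Let $\fu^-_j$ be its weight spaces and $\fu_j\subset\fu$ their duals. Put $Z:=Y_M\times_{\Bun_M}\Bun_{P^-}$. The group $\mathbb G_m$ acts on $Z$ as in Subsection \ref{degen}. By \eqref{van}, $Z\to Y_M$ is an iterated torsor under the vector bundles with fibers $H^1(X,\fu_j^-)$. Since $\mathbb G_m$-equivariant torsors under unipotent groups over an affine base have equivariant sections, we may assume that $Z=Y_M\times\mathbb A^r$, where $\mathbb G_m$ acts diagonally on $\mathbb A^r$ with positive weights. For the same reason, the trivialization on $\Sigma$ lifts equivariantly to the universal $P^-$-bundle.

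Let $\Gamma^-\subset\Gamma$ be the group of maps $\Sigma\to U^-$, on which $\mathbb G_m$ acts by conjugation. Translating by $\Gamma^-$, we get a morphism
$$
\cE:Z\times\Gamma^-\to\Bun_\Sigma,\qquad \cE\circ a\cong\nu(a)\cE\quad(a\in\mathbb G_m).
$$
It is smooth by the first equality in \eqref{van}.

{\it Step 2: the points off the zero section have type less than $\mu$.} Any bundle $E'$ on $Z$ degenerates to one on the zero section, so its type is at most $\mu'\le\mu$. Suppose that it equals $\mu$. Let $\mathbb V$ be an irreducible representation whose highest weight $\chi$ is a positive multiple of the $i$-th fundamental weight. The canonical $P$-reduction of $E'$ gives a line subbundle of $\mathbb V_{E'}$ of degree $\langle\chi,\mu\rangle$. The $P^-$-reduction gives a quotient line bundle of the same degree, and all slopes of the kernel are smaller, since $\langle\alpha_i,\mu\rangle>0$. So the subbundle maps isomorphically to the quotient. Thus the two reductions are everywhere opposite, the $P^-$-bundle reduces to $M$, and $E'$ lies on the zero section.

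{\it Step 3: the scaling relation.} Trivialize $|\omega_Z|\otimes|\cE^*\omega|^{-\frac12}$ by means of homogeneous algebraic sections. Under pullback by $a\in\mathbb G_m$, the section of $\omega_Z$ has weight $\sum_jj\,h^1(\fu_j^-)$. The fiber of $\omega$ at $E$ is $\det H^0(\ad E)\otimes\det H^1(\ad E)^{-1}$, so by \eqref{van} the section of $\cE^*\omega$ has weight $\sum_jj(h^1(\fu^-_j)+h^0(\fu_j))$. By the Riemann--Roch theorem,
$$
\frac12\sum_jj\big(h^1(\fu_j^-)-h^0(\fu_j)\big)=(g-1)\sum_jj\dim\fu_j=(g-1)|\nu|.
$$
So pullback by $\varpi\in\mathbb G_m(F)$ multiplies our trivialization by $q^{(1-g)|\nu|}$.

For a test function $f$ on $Z(F)$ and $v\in\pi$, let $[f,v]\in\cS(\pi)$ be the class of $(f\times\delta_K)\otimes v$. Here $\delta_K$ is the Haar probability measure on a compact open subgroup $K\subset\Gamma^-(F)$ fixing $v$; the class does not depend on $K$. Put $\gamma:=\nu(\varpi)^{-1}$. Pullback by $\varpi$ acts on classes in $\cS$ as $\gamma$, and takes $\delta_K$ to $\delta_{\gamma K\gamma^{-1}}$. Therefore
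\begin{equation}\label{scaling}
[f,v]=q^{(1-g)|\nu|}[f\circ\varpi,\gamma v].
\end{equation}

{\it Step 4: iteration.} Let $V_M\subset Y_M(F)$ be a ball around our point. Let $K_n:=\exp(\varpi^nL)$, where $L$ is a sufficiently small graded lattice in ${\rm Lie}\,\Gamma^-$, so that the $K_n$ are subgroups of $K_0$ whose cosets are the exponentials of the additive ones. Put
$$
V:=V_M\times\cO^r\times K_0,\qquad V^\sharp:=V_M\times(\varpi^{-1}\cdot\cO^r\setminus\cO^r)\times K_0,
$$
where the dot is the weighted action. By Step 2 and the induction assumption, $V^\sharp$ satisfies \eqref{dom}. So it suffices to show that $\cS_n(V,\pi)\subset\cS_n(V^\sharp,\pi)$.

The space $\cS_n(V,\pi)$ is spanned by the $[f,v]$ with $f$ of level $n$ on $V_M\times\cO^r$ and $v\in\pi^{K_n}$. The function $f\circ\varpi$ again has level $n$, and $\gamma v\in\pi^{K_n}$ because $\gamma K_n\gamma^{-1}\supset K_n$. Let $Rf$ be the restriction of $f\circ\varpi$ to $V_M\times\cO^r$. Iterating \eqref{scaling}, we get
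$$
[f,v]\equiv q^{(1-g)|\nu|j}[R^jf,\gamma^jv]\pmod{\cS_n(V^\sharp,\pi)},\qquad j\ge0.
$$
Let $K\subset\Gamma(F)$ be a compact open subgroup fixing $\cS_n(V)$, and $e_K$ the projector to $\pi^K$. The right hand side is the class of
$$
(R^jf\times\delta_{K_n})\otimes q^{(1-g)|\nu|j}e_K\gamma^jv.
$$
Both factors lie in fixed finite dimensional spaces. The first is bounded, and the second tends to zero by \eqref{growth}. Hence $[f,v]\in\cS_n(V^\sharp,\pi)$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Let $I$ be an open ideal. We first show that $\cS(\pi)^I$ has finite codimension in $\cS(\pi)$.

Let $V_0$ be as in Proposition \ref{bounded}. Let $V'$ be attached to $V_0$ by Proposition \ref{nilp}, and let $c'$ be the constant in \eqref{dom} for $V'$. Consider a pair $(y_0,\xi_0)$ with $y_0\in V_0$, $|\xi_0|=1$, a packet $f$ of order $n$ near it, and $v\in\pi$. There are three cases.

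1. If $\xi_0$ is not a pullback of a Higgs field, then the class of $f\otimes v$ is zero by Lemma \ref{vanish}.

2. If it is the pullback of a non-nilpotent Higgs field, then this class lies in $\cS(\pi)^I$ by Proposition \ref{ell}.

3. If it is the pullback of a nilpotent Higgs field, then by Proposition \ref{nilp} this class lies in $\cS_{n-c'-1}(V',\pi)\subset\cS_{n-1}(V_0,\pi)$.

The set of pairs $(y_0,\xi_0)$ is compact. So there are a partition of $V_0$ into balls $D$ and a number $n_0$ such that one of these conclusions holds for every packet of order $n>n_0$ on each $D$. These packets span the functions of level $n$ modulo those of level $n-1$. Hence
$$
\cS_n(V_0,\pi)\subset\cS_{n-1}(V_0,\pi)+\cS(\pi)^I,\qquad n>n_0.
$$
By Proposition \ref{bounded}, the spaces $\cS_n(V_0,\pi)$ exhaust $\cS(\pi)$. So
$$
\cS(\pi)=\cS_{n_0}(V_0,\pi)+\cS(\pi)^I,
$$
and the first summand is finite dimensional.

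A subspace on which every element of $I$ acts locally nilpotently meets $\cS(\pi)^I$ in zero, hence is finite dimensional. By Lemma \ref{open}(i), we can take for $I$ the annihilator of any vector $v\in\cS(\pi)$; this gives $\dim\bA v<\infty$. Taking for $v$ an eigenvector with character $\beta$, we get $I=\ker\beta$ and $\dim\cS(\pi)_\beta<\infty$. This proves (i).

By Lemma \ref{open}(ii), $\cS(\pi)$ has a $k$-structure preserved by all $H_\lambda(x)$. By (i), the character $\beta$ occurs in a finite dimensional submodule defined over $k$. The operators $H_\lambda(x)$ generate a finite dimensional $k$-algebra of endomorphisms of this submodule, and $\beta$ factors through it. This proves (ii). \qed

\section{Square integrability and proof of Theorem \ref{th2}}

The square of the norm of a Schwartz half-density is an integral over the variety $Y\times_{\Bun}Y$. A divisor at infinity of this variety gives two $G$-bundles on a surface which are identified outside a curve. We first study such pairs locally.

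\subsection{An isotropy lemma}

Let $\kappa$ be a field of characteristic zero, and
$$
R:=\kappa[[t,z]],\qquad\widehat R:=\kappa((t))[[z]],\qquad L:=\widehat R[z^{-1}].
$$
Let $h\in G(R[z^{-1}])$. By the Cartan decomposition, $h=h_1z^\nu h_2$ with $h_i\in G(\widehat R)$. Let $\nu_0$ be the coweight in the Cartan decomposition of $h|_{t=0}\in G(\kappa((z)))$.

Put $A_1:=\g(R)$, $A_2:=\Ad(h)A_1$, $\widehat A_i:=A_i\otimes\widehat R$, and
$$
J:=\g(R[z^{-1}])\cap(\widehat A_1+\widehat A_2).
$$
This is the reflexive hull of $A_1+A_2$. So it is a free $R$-module, dual to $A_1\cap A_2$ under the Killing form, and $Q:=J/(A_1+A_2)$ has finite length $\ell$.

Let $\partial$ be either $z\partial_z$ or a derivation of $\kappa[[t]]$, extended to $L$ coefficientwise. Put $\xi_\partial:=\partial h\cdot h^{-1}$. Differentiating the Cartan decomposition, we find
\begin{equation}\label{xi}
\xi_\partial\in\partial h_1\cdot h_1^{-1}+\widehat A_2,
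\end{equation}
so $\xi_\partial\in J$.

\begin{lemma}\label{iso}
(i) The submodule of $Q$ generated by all $\xi_\partial$ has length at most $\frac12\ell$.

(ii) The submodule generated by the $\xi_\partial$ with $\partial t=0$ has length at most $\frac12(\ell-|\nu|+|\nu_0|)$.
\end{lemma}

\begin{proof}
{\it Step 1: a pairing on $Q$.} For $\xi,\eta\in J$ write $\xi=\xi^{(1)}+\xi^{(2)}$ with $\xi^{(i)}\in\widehat A_i$, and set
$$
\{\xi,\eta\}:=(\xi^{(1)},\eta)\in L/(\widehat R+R[z^{-1}]).
$$
This does not depend on the decomposition, and vanishes for $\xi\in A_1+A_2$. It is skew-symmetric, since $(\xi^{(1)},\eta)+(\eta^{(1)},\xi)\equiv(\xi,\eta)$ modulo $\widehat R$. So it is an $R$-bilinear pairing on $Q$.

Suppose that $\{\xi,J\}=0$. Using dual bases of $J$ and $A_1\cap A_2$, we see that $\xi^{(1)}$ can be changed by an element of $\widehat A_1\cap\widehat A_2$ so as to lie in $\g(R[z^{-1}])$. Then $\xi^{(i)}\in A_i$. So the pairing on $Q$ is nondegenerate. Its target is the injective hull of the residue field of $R$. By Matlis duality, an isotropic submodule has length at most $\frac12\ell$.

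{\it Step 2: a cocycle.} Fix two derivations $\partial,\partial'$ as above. Use a basis of weight vectors to map $G$ to $SL(\g)=SL_N$. On $SL_N(L)$ consider the Polyakov--Wiegmann 2-cocycle
$$
c(a,b):=\Tr(a^{-1}\partial a\cdot\partial'b\,b^{-1})\in L/\widehat R.
$$
It vanishes on each standard parahoric subgroup, as the standard lattices are stable under $\partial,\partial'$. The group $SL_N(L)$ is the amalgamated sum of these subgroups along their intersections (\cite{T}). So the central extension defined by $c$ splits: there is a function $\psi:SL_N(L)\to L/\widehat R$ which vanishes on the standard parahorics and satisfies
\begin{equation}\label{psi}
\psi(ab)=\psi(a)+\psi(b)+c(a,b).
\end{equation}
The monomial matrices in $SL_N(L)$ with entries $\pm z^j$ form a group on which $c=0$, and which is generated by elements of standard parahorics. So $\psi$ vanishes on them too. Since also $c(z^\nu,h_2)=0$, formulas \eqref{psi} and \eqref{xi} give
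\begin{equation}\label{psih}
\psi(h)=c(h_1,z^\nu h_2)\equiv(\xi_\partial^{(1)},\xi_{\partial'})\pmod{\widehat R}.
\end{equation}

On the other hand, the ring $R[z^{-1}]=\kappa[[t]]((z))$ is Euclidean with respect to the order in $t$ of the lowest coefficient. So $SL_N(R[z^{-1}])$ is generated by elementary matrices, hence by $SL_N(R)$ and the above monomial matrices. Writing $\Ad(h)=a_1\cdots a_m$ in these generators, we get
\begin{equation}\label{psisum}
\psi(h)=\sum_{i=2}^m c(a_1\cdots a_{i-1},a_i)\in R[z^{-1}]/R.
\end{equation}
Thus $\{\xi_\partial,\xi_{\partial'}\}=0$, which proves (i).

{\it Step 3: derivations which kill $t$.} Multiplying $h$ on both sides by elements of $G(\kappa[[z]])$ does not affect the statement, so assume that $h|_{t=0}=z^{\nu_0}$. Let $\partial t=\partial't=0$. The reduction of \eqref{psisum} modulo $t$ is the value at $z^{\nu_0}$ of the function $\psi$ constructed in the same way over $\kappa((z))$. This value is zero, so by \eqref{psih}
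\begin{equation}\label{divt}
(\xi_\partial^{(1)},\xi_{\partial'})\in\widehat R+tR[z^{-1}].
\end{equation}
If $\partial z=0$ then $\xi_\partial$ vanishes at $t=0$, i.e., lies in $tJ$. For $\partial=z\partial_z$ the same is true of $\xi_\partial-\nu_0$, which has the same class in $Q$. If $\partial'z=0$, subtracting $\nu_0$ from $\xi^{(1)}_\partial$ preserves \eqref{divt}.

The formula $\{t\xi,t\eta\}':=\{\xi,t\eta\}$ defines a nondegenerate skew-symmetric pairing on $tQ$. Dividing \eqref{divt} by $t$, we see that $\{\xi_\partial,\xi_{\partial'}\}'=0$ if $\partial'z=0$. The remaining cases follow by skew-symmetry. So the length of the submodule in (ii) is at most half the length of $tQ$.

Finally, $Q/tQ$ is the quotient of the lattice $J/tJ\subset\g(\kappa((z)))$ by the sum of the reductions of $A_1$ and $A_2$. Since $\det J=z^{-|\nu|}\det A_1$, the reduction of $A_1$ has colength $|\nu|$ in $J/tJ$. Its colength in the sum is $|\nu_0|$. So $tQ$ has length $\ell-|\nu|+|\nu_0|$.
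\end{proof}

\subsection{The convergence of the integral}

Let $\Sigma'$ be an effective divisor, and $Y\to\Bun_{\Sigma'}$ an \'etale morphism such that $H^0(X,\ad E(-\Sigma'))=0$ for all bundles $E$ on $Y$. Let $Y_2:=Y\times_{\Bun}Y$. This is a smooth variety, affine over $Y\times Y$. For a test section $f$ on $Y$, the product $f(y_1)f(y_2)$ is a density on $Y_2(F)$.

Let $S\subset\Sigma'$ be a reduced divisor, possibly empty. Comparing the two trivializations on $S$, we get a morphism $\gamma$ from $Y_2$ to the group of maps $S\to G$. Let $\Xi$ be the Harish-Chandra function of this group. Let $\norm\gamma$ be the product over $x\in S(\overline F)$ of the largest absolute value of a minor of $\Ad\gamma(x)$. Recall (\cite{W}, II.1 and III.2) that matrix coefficients of tempered representations are $O(\Xi(\gamma)\norm\gamma^{\varepsilon})$, and that
\begin{equation}\label{HC}
\Xi(\gamma)=O(\norm\gamma^{-\frac12+\varepsilon}),\qquad\varepsilon>0.
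\end{equation}

\begin{proposition}\label{conv}
If $2g-2+\deg S>0$ then
$$
\int_{Y_2(F)}|f(y_1)f(y_2)|\,\Xi(\gamma)<\infty.
$$
\end{proposition}

\begin{proof}
Embed $Y_2$ as a dense open subset in a smooth variety $\overline Y_2$, proper over $Y\times Y$, so that the complement is a divisor with simple normal crossings. We may also assume that the fractional ideal generated by the products of minors which define $\norm\gamma$ is invertible. For a boundary component $D$, let $m_D$ be the order of the pole of this ideal along $D$. Let $o_D\in\frac12\mathbb Z$ be the order of vanishing along $D$ of the density, relative to a logarithmic volume form. The integral is taken over a compact subset of $\overline Y_2(F)$. So by \eqref{HC} it suffices to show that
\begin{equation}\label{goal}
o_D+\tfrac12m_D>0.
\end{equation}

Extend scalars to $\overline F$ and write the completed local ring of $D$ as $\kappa_0[[z]]$. Let $\kappa$ be the algebraic closure of $\kappa_0$. Let $\Theta$ be the pullback of the logarithmic tangent bundle to $\kappa[[z]]$. It has a basis consisting of $z\partial_z$ and of derivations of $\kappa$ over $\overline F$.

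On the surface $X\times{\rm Spec}\,\kappa[[z]]$ we have two $G$-bundles, identified for $z\ne0$. Let $\nu$ be their relative position at the generic point of the curve $z=0$, and $\nu_x$ the relative position of their restrictions to $x\in S(\overline F)$. Then $m_D=\sum_x|\nu_x|$. Also $\nu\neq0$: otherwise the identification would extend to the whole surface by Hartogs' theorem, and $D$ would not lie in the boundary.

Let $A_1,A_2$ be the adjoint bundles, $J$ the reflexive hull of $A_1+A_2$, and $\ell$ the length of $Q=J/(A_1+A_2)$. At each closed point of the surface we are in the situation of Lemma \ref{iso}. At the points of $S(\overline F)$ we may take $t$ defined over $\overline F$, so that our derivations kill it. Consider the complex
$$
\mathcal C:=\big[A_1(-\Sigma')\oplus A_2(-\Sigma')\to J\big]
$$
in degrees $0,1$. We have $H^0(\mathcal C)=0$ by the assumption on $Y$. The cokernel of the differential has support finite over $\kappa[[z]]$. Hence $H^2(\mathcal C)=0$, and $H^1(\mathcal C)$ maps onto $H^0(Q)$.

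There is a Kodaira--Spencer map $\Theta\to H^1(\mathcal C)$. Namely, lift $\partial\in\Theta$ to each of the two bundles over the members of an affine cover, compatibly with the trivializations on $\Sigma'$. The differences of lifts to the $i$-th bundle lie in $A_i(-\Sigma')$. The difference of the lifts to the two bundles is locally $\pm\xi_\partial$ modulo $A_1+A_2$, so it lies in $J$. These differences form a cocycle. After inverting $z$, this map is the usual description of the tangent space to $Y_2$. So it is injective, and its cokernel has finite length $\ell'$. By Lemma \ref{iso},
\begin{equation}\label{ellprime}
\ell'\ge\frac\ell2+\frac12\sum_{x\in S(\overline F)}(|\nu|-|\nu_x|).
\end{equation}

Let $\Theta_i=H^1(A_i(-\Sigma'))$ be the two pullbacks of the tangent bundle of $Y$. Then
$$
\det\Theta=z^{\ell'}\det H^1(\mathcal C)=z^{\ell'}\det\Theta_1\otimes\det\Theta_2\otimes\det R\Gamma(J).
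$$
The two pullbacks of $\omega$ are $\det R\Gamma(A_i)=z^{\chi(J/A_i)}\det R\Gamma(J)$, where $\chi$ is the Euler characteristic over $\kappa$. So, using the exact sequence
$$
0\to J/(A_1\cap A_2)\to J/A_1\oplus J/A_2\to Q\to0,
$$
we get
$$
o_D=\ell'-\tfrac12\chi(J/A_1)-\tfrac12\chi(J/A_2)=\ell'-\tfrac12\ell-\tfrac12\chi(J/(A_1\cap A_2)).
$$

The sheaf $J/(A_1\cap A_2)=J/J^*$ is self-dual for the functor $\mathcal Ext^1(-,\cO)$. It is filtered by the kernels of the powers of $z$, and the subquotients are vector bundles on the curve $z=0$, of total rank $2|\nu|$. The normal bundle of this curve is trivial, so the functor takes each subquotient to its dual. Hence their total degree is zero, and $\chi(J/J^*)=2(1-g)|\nu|$. Together with \eqref{ellprime} this yields
$$
o_D+\tfrac12m_D\ge\tfrac12(2g-2+\deg S)|\nu|>0,
$$
which is \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

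Let $E\in\Bun_\Sigma(F)$. Choose a divisor of large degree, disjoint from $\Sigma$, on which $E$ is trivial, and let $\Sigma'$ be its union with $\Sigma$. Then $E$ lies on a chart $Y\to\Bun_{\Sigma'}\to\Bun_\Sigma$ with $Y$ as in the previous subsection. As in Lemma \ref{compare}, test sections can be moved to such charts without changing their fiber integrals, and positivity is preserved. So it suffices to consider $f\otimes v$ with $f$ a test section on $Y$.

In case (a), the norm of $\iota(f\otimes v)$ at each point is at most $\norm v$ times the integral of $|f|$ over the fiber of $Y\to\Bun$. By Fubini's theorem, the square of the $L^2$ norm of this fiber integral is the integral in Proposition \ref{conv} with $S=\emptyset$.

In case (b), $v$ is a twisted half-density on the flag variety $\mathcal B$ of $\Gamma$, and $Y\times\mathcal B$ is a chart of the stack of parabolic bundles. The square of the norm of the fiber integral of $|f|\otimes|v|$ is
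$$
\int_{Y_2(F)}|f(y_1)f(y_2)|\,\langle\gamma|v|,|v|\rangle.
$$
Since $|v|$ is bounded by a multiple of the spherical vector, the last factor is $O(\Xi(\gamma))$. So the integral is finite by Proposition \ref{conv} with $S=\Sigma$.

In both cases the image of $\iota$ contains all locally constant sections with compact support in the locus of finite automorphism groups. So it is dense, and (i) is proved.

By \eqref{H}, Hecke operators take nonnegative test sections to finite sums of such. So by (i) all the integrals involved converge absolutely, and Fubini's theorem applies. It shows that $\iota$ intertwines $H_\lambda(x)$ with the corresponding integral operator, and that
$$
\langle\iota H_\lambda(x)a,\iota b\rangle=\langle\iota a,\iota H_{-w_0\lambda}(x)b\rangle,\qquad a,b\in\cS(\pi),
$$
both sides being the same integral over the Hecke correspondence (cf. \cite{EFK1}, Section 1.2). Hence on every finite dimensional submodule of $\iota(\cS(\pi))$ the Hecke operators are commuting normal operators. By Theorem \ref{th1}, $\iota(\cS(\pi))$ is therefore the orthogonal direct sum of the finite dimensional eigenspaces $\iota(\cS(\pi)_\beta)$. Since it is dense, the closures of the Hecke operators are diagonal in this decomposition. This proves (ii). \qed

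\section{Examples}

\subsection{Parabolic bundles}

Let $\Sigma$ be reduced, $2g-2+\deg\Sigma>0$, and let $\pi$ be the unramified unitary principal series with parameters $q^{s_1},\dots,q^{s_m}$. It is defined over the field $\mathbb Q(\sqrt p,q^{s_1},\dots,q^{s_m})$. So we obtain

\begin{corollary}
The eigenvalues of Hecke operators on $\cH(\pi)$ are algebraic over $\mathbb Q(q^{s_1},\dots,q^{s_m})$. In the untwisted case, as well as for $\Sigma=\emptyset$, each joint eigenvalue takes all its values in one number field.
\end{corollary}

For $G=PGL_2$, $X=\mathbb P^1$ and four points, the untwisted operators at rational points are, up to normalization, Kontsevich's operators $T_x$. Thus we recover the algebraicity theorem of \cite{EFK2}.

\subsection{Wild ramification}

Let $g\ge2$ and $\Sigma=2x$ with $x\in X(F)$, so that $\Gamma(F)=G(F)\ltimes\g(F)$. Let $\mathbf O\subset\g(F)$ be a semisimple $G(F)$-orbit, and $\pi=C_c^\infty(\mathbf O)$, where $a\in\g(F)$ acts by multiplication by $e((a,\cdot))$. This representation is unitary, since $\mathbf O$ has an invariant measure, and admissible, since $\mathbf O$ is closed. It is defined over $\overline{\mathbb Q}$. So the Hecke spectrum on $\cH(\pi)$ is pure point and algebraic. The corresponding Higgs fields have a second order pole at $x$ with leading term in $\mathbf O$.

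\subsection{Two points on the projective line}

Let $X=\mathbb P^1$, $\Sigma=0+\infty$ and $\pi=\pi_1\boxtimes\pi_1^\vee$, where $\pi_1$ is an irreducible square integrable representation of $G(F)$. Here $2g-2+\deg\Sigma=0$, but \eqref{growth} still holds by Casselman's criterion. In this case Theorem \ref{th1} agrees with the more precise result of \cite{BK3}, by which $\cS(\pi)$ is one-dimensional.

\subsection{Homogeneous kernels}

Finally, let us see where our argument stops for the operator $A_{P,s}$ of \cite{EK} with homogeneous $P$. It commutes with the dilations by $x\in\mathbb Z_p^\times$, which depend on $x$ in a locally constant way on test functions. As in Subsection \ref{sep}, oscillating combinations of dilations control all packets near a point $y_0\neq0$. So the role of the nilpotent cone is played by the cotangent line at $0$. But there is no second chart in which these covectors become shorter, so Proposition \ref{nilp} has no analogue. Accordingly, each isotypic component of $\mathbb Z_p^\times$ contains one new function on every sufficiently high level, and it is on these components that the $q$-difference equations of \cite{EK} appear.

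\end{document}
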